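\documentclass[10pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\setminus}
\newcommand{\e}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Equidimensional immersions of Stein manifolds]
{Parallelizable Stein surfaces and threefolds \\ are Riemann domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32E10, 32E30, 32H02, 32M17, 32Q28}
\keywords{Stein manifolds, holomorphic immersions, Riemann domains, Runge approximation}

\begin{abstract}
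Let $X$ be a Stein manifold of dimension $n\le 3$ with trivial tangent bundle.
We construct a locally biholomorphic map $X\to\C^n$, answering a question of
Gromov in dimensions two and three. The map can be found in every formal class,
with approximation on a holomorphically convex set and jet interpolation on a
subvariety, and the Stein structure is not changed. The main step is a Runge
theorem for locally biholomorphic maps on convex sets in $\C^2$ and $\C^3$.
The question remains open for $n\ge 4$.
\end{abstract}
\maketitle

\section{Introduction}
Gunning and Narasimhan \cite{GN} proved in 1967 that every open Riemann surface
admits a holomorphic immersion into $\C$. For a Stein manifold $X$ of dimension
$n>1$, maps $X\to\C^q$ of maximal rank satisfy the homotopy principle when
$q>n$, by Eliashberg and Gromov \cite{EG}, and when $q<n$, by Forstneri\v c
\cite{F1}. In the remaining case $q=n$ the tangent bundle of $X$ must be
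trivial, and Gromov asked whether this is sufficient (\cite[p.\ 70]{G}; see also
the problems in \cite{F1}). To our knowledge the question has been open for
every $n>1$. In this paper we answer it for $n=2$ and $n=3$.

A {\em coframe} on $X$ is a continuous complex vector bundle isomorphism
$TX\to X\times\C^n$. The following is a special case of theorem \ref{T3.1} below.

\begin{theorem}
\label{Tmain1}
Let $X$ be a Stein manifold of dimension $n\in\{2,3\}$. Every coframe on $X$ is
homotopic, through coframes, to the differential of a holomorphic immersion
$X\to\C^n$. In particular, $X$ is a Riemann domain over $\C^n$ if and only if
$c_1(X)=0$.
\end{theorem}

The last statement follows from the first because $X$ has the homotopy type of
a CW complex of dimension $\le 3$, over which a complex vector bundle with
$c_1=0$ is trivial. It applies, for example, to every smooth closed complex
hypersurface in $\C^3$ or $\C^4$, and to every contractible Stein surface or
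threefold.

The closest earlier result is due to Forstneri\v c and Slapar
\cite[\S 6]{FS1}, who obtain an immersion after deforming the Stein structure of
$X$. For a fixed structure, Forstneri\v c \cite{F1}, \cite{F2} reduced Gromov's
question to an approximation problem on convex sets. The proofs for $q\ne n$ do
not solve that problem. They remove a degeneracy locus of codimension at least
two, whereas for $q=n$ this locus is a hypersurface, whose complement may be
hyperbolic. Our second theorem supplies the missing approximation result.

\begin{theorem}
\label{Tmain2}
Let $n\in\{2,3\}$ and let $K\subset\C^n$ be a compact convex set. Every locally
biholomorphic map from a neighborhood of $K$ to $\C^n$ is a uniform limit on
$K$ of locally biholomorphic maps $\C^n\to\C^n$.
\end{theorem}

One step of the proof resembles the idea behind the soft Oka principle of \cite{FS1} and
\cite{FS2}. There one does not extend a given map. Instead, one pushes the
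source into the region where the map is already holomorphic, namely a thin
neighborhood of a subvariety with some handles attached, and pays for this with
a change of the complex structure. We make such a push only over finitely many
arcs in one coordinate plane. Over arcs it can be carried out by an entire
immersion, so the structure does not change. Each gap between the arcs is then
attached along a set that has been pushed into a thin neighborhood of a complex
hyperplane. On such a neighborhood an explicit formula gives entire immersions
that approximate the map, and we use them to fill the gaps.

Extending first over arcs and then over the gaps is modeled on the work of
Alarc\'on and Forstneri\v c \cite{AF} on maps from Riemann surfaces. Treating the
other variables as parameters across a half-space cut is an idea of Kusakabe
\cite{K}. The exponential substitution in \eqref{eq:F} was used by Buzzard and
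Lu \cite{BL} to avoid the graph of a meromorphic function.

Here is an application. A {\em formal contact form} on a complex threefold is a
pair of continuous forms $(\alpha,\beta)$, of types $(1,0)$ and $(2,0)$, such
that $\alpha\wedge\beta$ has no zeros. In \cite{F3} such pairs are realized by
holomorphic contact forms on Stein domains diffeotopic to $X$. We can now
realize them on $X$ itself.

\begin{corollary}
Every formal contact form on a Stein threefold $X$ is homotopic to
$(\alpha_1,d\alpha_1)$ for some holomorphic contact form $\alpha_1$ on $X$.
\end{corollary}

\begin{proof}
We have $TX=\ker\alpha\oplus\ker\beta$. The form $\beta$ reduces the structure
group of $\ker\alpha$ to $SL_2(\C)$, which is $2$-connected. Hence there is a
coframe $\theta$ with $\alpha=\theta_3$ and $\beta=\theta_1\wedge\theta_2$.
Deform $\theta$ to $df$ by theorem \ref{Tmain1}, and then follow the path
$(df_3+sf_1df_2,\,df_1\wedge df_2)$, $s\in[0,1]$.
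\end{proof}

The main lemma, valid in every dimension, is proved in \S 2. Theorems
\ref{Tmain1} and \ref{Tmain2} are proved in \S 3. For $n=3$ the proof needs a
preliminary change of coordinates, which is constructed in \S 4. There we also
explain why our argument stops at $n=3$.

\section{The main lemma}
All immersions below are holomorphic. An {\em entire immersion} of $\C^n$ is a
locally biholomorphic map $\C^n\to\C^n$. We say that a map is {\em approximable}
on an open set $W\subset\C^n$ if it is a limit of entire immersions, uniformly
on compacts in $W$. If $f$ is approximable on $W$ and $g\colon W'\to W$ is
approximable on $W'$, then $f\circ g$ is approximable on $W'$.

We shall use two facts from \cite{F1}. The first is a consequence of the inverse
function theorem and the Cauchy estimates \cite[Lemma 5.1]{F1}. The second is
the compositional splitting theorem \cite[Theorem 4.1]{F1}.
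\begin{itemize}
\item[(A)] Let $g$ be a locally biholomorphic map on a neighborhood $N$ of a
compact set $C$. There is a neighborhood $\wt C$ of $C$ such that every
holomorphic map $F$ sufficiently close to $g$ on $N$ satisfies $g=F\circ\gamma$
on $\wt C$, where $\gamma$ is injective and holomorphic. Moreover,
$\gamma\to\id$ as $F\to g$.
\item[(B)] Let $B_0,B_1\subset\C^n$ be compact sets such that $B_0\cup B_1$ has
a basis of Stein neighborhoods and
$\overline{B_0\bs B_1}\cap\overline{B_1\bs B_0}=\emptyset$. Let $\wt C$ be a
neighborhood of $C=B_0\cap B_1$. There are neighborhoods $U_0\supset B_0$ and
$U_1\supset B_1$ with the following property. Every injective holomorphic map
$\gamma\colon\wt C\to\C^n$ sufficiently close to the identity satisfies
$\gamma\circ\alpha=\beta$ near $C$, where $\alpha\colon U_0\to\C^n$ and
$\beta\colon U_1\to\C^n$ are injective holomorphic maps which tend to the
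identity as $\gamma$ does.
\end{itemize}

We write points of $\C^n$ as $(x,t)\in\C^{n-1}\times\C$ and set $\pi(x,t)=t$.
For $L\subset\C^n$, $E\subset\C$ and $t\in\C$ let
$$
	L|_E=L\cap\pi^{-1}(E),\qquad L(t)=\{x\colon (x,t)\in L\}.
$$

\begin{lemma}
\label{Mainlemma}
Let $L\subset\C^n$ $(n\ge 2)$ be a compact convex set, let
$K=L\cap\{\Re t\le 0\}$, and let $f\colon U\to\C^n$ be an immersion of an open
set $U\supset K$. Assume that for every $c\in i\R$ the map $f$ is approximable
on some neighborhood of the slice $L(c)\times\{c\}$. Then $f$ is a uniform limit
on $K$ of immersions defined in neighborhoods of $L$.
\end{lemma}

\begin{proof}
Let $I=\pi(L)\cap i\R$. If $I$ is empty then $K=L$ or $K=\emptyset$, so we may
assume that $I$ is a compact segment or a point.

Choose points $c_1,\ldots,c_N\in I$, listed from bottom to top, such that $c_1$
and $c_N$ are the endpoints of $I$. The rays $\ell_j=c_j+[0,\infty)$ cut the
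half-plane $\{\Re t>0\}$ into domains $G_0,\ldots,G_N$, numbered so that
$\ell_j$ separates $G_{j-1}$ from $G_j$. Set $I_j=I\cap\overline G_j$. A
neighborhood of $L(c)\times\{c\}$ contains $L|_J$ for every sufficiently short
interval $J$ around $c$. By compactness we may therefore choose the points
$c_j$, and open sets $W_0,\ldots,W_N\subset U$, such that
$$
	L|_{I_j}\subset W_j \quad\text{and $f$ is approximable on $W_j$},
	\qquad j=0,\ldots,N.
$$

{\em Step 1: deforming the source over the rays.}
For $j=1,\ldots,N$ choose a point $x_j\in L(c_j)$, an open convex set
$Q_j\supset L(c_j)$, and an open disc $D_j$ centered at $c_j$ such that
$$
	Q_j\times D_j\subset W_{j-1}\cap W_j,\qquad L(t)\subset Q_j\ \ (t\in D_j).
$$
Fix $R>\max_L\Re t$ and set
$$
	E=\pi(K)\cup\bigcup_{j=1}^N\,[c_j,c_j+R].
$$
This is a compact subset of $\C$ with connected complement. Given
$\delta\in(0,1)$, define continuous maps $\lambda\colon E\to(0,1]$ and
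$\mu\colon E\to\C^{n-1}$ as follows. On $\pi(K)$ let $\lambda=1$ and $\mu=0$.
At $t=c_j+s$, where $0\le s\le R$, let
$$
	\lambda(t)=\max\{1-s/\delta,\ \delta\},\qquad \mu(t)=(1-\lambda(t))x_j.
$$
For $(x,t)\in L|_E$ set
$$
	\Phi_0(x,t)=\Bigl(\lambda(t)x+\mu(t),\ c_1+\int_{c_1}^t\lambda(\zeta)\,d\zeta\Bigr),
$$
where the integral is taken along a path in $E$. Then $\Phi_0$ is the identity
on $K$.

We claim that $\Phi_0(L|_{\ell_j})\subset Q_j\times D_j$ when $\delta$ is
small. Let $t=c_j+s$. The last component of $\Phi_0(x,t)$ lies within
$(1+R)\delta$ of $c_j$, and the first one equals $x_j+\lambda(t)(x-x_j)$. If
$s\le\delta$ then $x\in Q_j$, so this point lies in $Q_j$ by convexity. If
$s\ge\delta$, its distance from $x_j$ is at most $\delta\operatorname{diam}L$.
This proves the claim, and we fix such a $\delta$.

By Mergelyan's theorem there are polynomial maps $p$ and $q$ which approximate
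$\log\lambda$ and $\mu$, respectively, uniformly on $E$. The map
$$
	\Phi(x,t)=\Bigl(e^{p(t)}x+q(t),\ c_1+\int_{c_1}^t e^{p(\zeta)}\,d\zeta\Bigr)
$$
has Jacobian $e^{np(t)}$, so it is an entire immersion. Every point of $E$ is
joined to $c_1$ by a path in $E$ of uniformly bounded length. Hence $\Phi$ can
be made as close as we wish to $\Phi_0$ on $L|_E$.

The set $L|_{bG_j}$ is the union of $L|_{I_j}$ and of the parts of $L$ over the
rays that bound $G_j$. For a close enough approximation we therefore have
\begin{equation}
\label{eq:Phi}
	\Phi(L|_E)\subset U,\qquad \Phi(L|_{bG_j})\subset W_j\quad(j=0,\ldots,N).
\end{equation}
We fix $\Phi$ and set $g=f\circ\Phi$. This is an immersion of the neighborhood
$\Phi^{-1}(U)$ of $L|_E$. It is as close as desired to $f$ on $K$, and it is
approximable on each of the sets $\Phi^{-1}(W_j)$.

{\em Step 2: filling the gaps.}
Let $d(t)$ be the distance from $t$ to the closed set
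$\C\bs(G_0\cup\cdots\cup G_N)$. The part of $L$ over this set is $L|_E$. For
$\eta>0$ put
$$
	B_0=\{(x,t)\in L\colon d(t)\le 2\eta\},\qquad
	B_1=\{(x,t)\in L\colon d(t)\ge \eta\}.
$$
Then $B_0\cup B_1=L$, and the pair $(B_0,B_1)$ satisfies the hypotheses of (B).
The intersection $C=B_0\cap B_1$ is the disjoint union of the compact sets
$C_j=C\cap\pi^{-1}(G_j)$. For small $\eta$, the set $B_0$ lies in any given
neighborhood of $L|_E$, and $C_j$ lies in any given neighborhood of
$L|_{bG_j}$. By \eqref{eq:Phi} we can fix $\eta$ such that
$$
	B_0\subset\Phi^{-1}(U),\qquad C_j\subset\Phi^{-1}(W_j)\quad(j=0,\ldots,N).
$$

Choose entire immersions $F_j$ which approximate $g$ on a fixed neighborhood of
$C_j$. Define $F$ on the neighborhood $\pi^{-1}(G_0\cup\cdots\cup G_N)$ of $B_1$
by setting $F=F_j$ on $\pi^{-1}(G_j)$. By (A) we have $g=F\circ\gamma$ on a fixed
neighborhood of $C$, with $\gamma$ as close to the identity as we wish. Let
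$\alpha$ and $\beta$ be given by (B). Then $g\circ\alpha$ is an immersion near
$B_0$, the map $F\circ\beta$ is an immersion near $B_1$, and
$$
	g\circ\alpha=F\circ\gamma\circ\alpha=F\circ\beta\quad\text{near } C.
$$
Together they define an immersion of a neighborhood of $L$. On $K\subset B_0$ it
equals $g\circ\alpha$, which tends to $g$ as the approximation by the maps $F_j$
improves.
\end{proof}

\begin{remark}
The size of the neighborhoods in the hypothesis of lemma \ref{Mainlemma} plays
no role. Thinner neighborhoods only increase the number of rays, and all gaps
are filled at the same time. This is why no estimate of the maps $F_j$ away from
the sets $C_j$ is needed.
\end{remark}

\section{Proof of theorems \ref{Tmain1} and \ref{Tmain2}}
Taking $K=A=\emptyset$ in the following result gives theorem \ref{Tmain1}.

\begin{theorem}
\label{T3.1}
Let $X$ be a Stein manifold of dimension $n\in\{2,3\}$, let $K\subset X$ be a
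compact $\cO(X)$-convex set, and let $A\subset X$ be a closed complex
subvariety. Assume that $f$ is a holomorphic map from a neighborhood of
$K\cup A$ to $\C^n$, and that $\theta$ is a coframe on $X$ with $\theta=df$ near
$K\cup A$. For every $\e>0$ and every integer $r\ge 1$ there is an immersion
$\wt f\colon X\to\C^n$ such that
\begin{itemize}
\item[(i)] $|\wt f-f|<\e$ on $K$,
\item[(ii)] $\wt f$ agrees with $f$ to order $r$ along $A$, and
\item[(iii)] $d\wt f$ is homotopic to $\theta$ through coframes.
\end{itemize}
\end{theorem}

We first prove theorem \ref{Tmain2}. The hypothesis of the main lemma will be
verified with the help of two further lemmas. The first one extends an immersed
hypersurface to an immersion which is entire in the normal direction.

\begin{lemma}
\label{Lruled}
Let $n\in\{2,3\}$, let $V\subset\C^{n-1}$ be an open convex set, and let
$h=(h_1,\ldots,h_n)\colon V\to\C^n$ be an immersion. If $n=3$, assume in addition
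that $h_1$ has no critical points. Then there is an approximable immersion
$F\colon V\times\C\to\C^n$ with $F(x,0)=h(x)$ for all $x\in V$.
\end{lemma}

\begin{proof}
Let $\Pi\subset\C^n$ be the plane spanned by the last two basis vectors
$e_{n-1},e_n$. For $x\in V$ consider the linear form
$$
	\xi_x(v)=\det\bigl(\partial_1h(x),\ldots,\partial_{n-1}h(x),v\bigr).
$$
Call a point $x$ {\em bad} for $h$ if $\xi_x|_\Pi=0$. This happens precisely when
$dh_x$ is not injective, or when $n=3$ and $x$ is a critical point of $h_1$. By
assumption there are no bad points. Cartan's theorem B therefore gives a
holomorphic map $\nu\colon V\to\Pi$ with $\xi(\nu)=1$.

For $s\in\C$ we have
\begin{equation}
\label{eq:affine}
	\det\bigl(\partial_1h+s\,\partial_1\nu,\ldots,
	\partial_{n-1}h+s\,\partial_{n-1}\nu,\ \nu\bigr)=1+bs
\end{equation}
for some $b\in\cO(V)$. This is clear for $n=2$. For $n=3$ the coefficient of
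$s^2$ is $\det(\partial_1\nu,\partial_2\nu,\nu)$, which vanishes because all three
vectors lie in $\Pi$. Set
\begin{equation}
\label{eq:F}
	\phi(x,t)=\frac{e^{b(x)t}-1}{b(x)}=\sum_{j\ge 1}\frac{b(x)^{j-1}t^j}{j!},
	\qquad F(x,t)=h(x)+\phi(x,t)\,\nu(x).
\end{equation}
We have $\partial_tF=(\partial_t\phi)\nu$ and
$\partial_jF=\partial_jh+\phi\,\partial_j\nu+(\partial_j\phi)\nu$. By
\eqref{eq:affine} the Jacobian of $F$ equals
$$
	(\partial_t\phi)(1+b\phi)=e^{2bt}\ne 0.
$$
Thus $F$ is an immersion with $F(x,0)=h(x)$.

The map $F$ depends continuously on $(h,\nu)$ in the topology of locally uniform
convergence. To prove that it is approximable, it therefore suffices to
approximate $(h,\nu)$ on a given compact convex set $Q\subset V$ by an entire
pair $(\wt h,\wt\nu)$ such that $\wt\nu$ has values in $\Pi$ and
$\wt\xi(\wt\nu)=1$. Here $\wt\xi$ is the form associated with $\wt h$.

Choose a compact convex set $Q'\subset V$ containing $Q$ in its interior, and a
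polynomial map $P$ close to $h$ near $Q'$. The differentials which occur at bad
points form an algebraic set of codimension two in the space of
$n\times(n-1)$ matrices. Hence, after adding a small generic linear map to $P$,
the set $T\subset\C^{n-1}$ of its bad points has dimension at most $n-3$. It is
disjoint from $Q'$. If $n=2$ then $T=\emptyset$, and we take $\wt h=P$.

If $n=3$ then $T$ is finite. We take $\wt h=P\circ\kappa$, where
$\kappa\colon\C^2\to\C^2\bs T$ is an immersion close to the identity near $Q$,
obtained as follows. For large $R$ the immersion
$$
	\kappa_0(x)=\bigl(R(1-e^{-x_1/R}),\,x_2\bigr)
$$
is close to the identity on $Q'$ and omits the line $\{x_1=R\}$. We move the
points of $T$ to this line one at a time. Given $a\in T$, choose a linear form
$l$ which is not a multiple of $x_1$, which separates $a$ from the current
positions of the other points, and which satisfies $l(a)\notin l(Q')$. Take
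$v\in\ker l$ with $v_1=1$. Choose a polynomial $u$ which is small on $l(Q')$,
equals $R-a_1$ at $l(a)$, and vanishes at the $l$-images of the other points.
The shear $x\mapsto x+u(l(x))v$ moves $a$ to the line and fixes the other points.
Both the shear and its inverse are close to the identity on $Q'$. If $\omega$ is
the composition of these shears, then $\kappa=\omega^{-1}\circ\kappa_0$ has the
required properties.

In both cases $\wt h$ has no bad points in $\C^{n-1}$. Hence there is an entire
map $\nu^0$ into $\Pi$ with $\wt\xi(\nu^0)=1$, and the vector
$$
	\nu^1=\wt\xi(e_n)\,e_{n-1}-\wt\xi(e_{n-1})\,e_n
$$
spans $\Pi\cap\ker\wt\xi$ at every point. Near $Q$ the map $\nu/\wt\xi(\nu)$ is
close to $\nu$, and it has the form $\nu^0+w\nu^1$ with $w$ holomorphic.
Replacing $w$ by a polynomial approximation gives $\wt\nu$.
\end{proof}

For the next lemma we recall the Anders\'en--Lempert theorem \cite{AL}, in the
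form given by Forstneri\v c and Rosay \cite[Theorem 1.1]{FR}. Let
$\gamma_s\colon\Omega\to\C^n$ $(n\ge 2,\ s\in[0,1])$ be a smooth isotopy of
injective holomorphic maps such that $\gamma_0=\id$ and every $\gamma_s(\Omega)$
is Runge in $\C^n$. Then $\gamma_1$ is a limit of automorphisms of $\C^n$,
uniformly on compacts in $\Omega$.

\begin{lemma}
\label{Lgerm}
Let $Q\subset\C^{n-1}$ $(n\ge2)$ be a compact convex set. Let $\gamma$ be a locally
biholomorphic map near $Q\times\{0\}$ such that $\gamma(x,0)=(x,0)$ for all $x$
near $Q$. Then $\gamma$ is approximable on a neighborhood of $Q\times\{0\}$.
\end{lemma}

\begin{proof}
Write $\gamma(x,t)=(x+tu(x,t),\,tv(x,t))$. The Jacobian of $\gamma$ at $(x,0)$
equals $v(x,0)$, so $v(x,0)=e^{w(x)}$ on a convex neighborhood of $Q$. The map
$(x,t)\mapsto(x,e^{w(x)}t)$ is approximable, as one sees by approximating $w$
with polynomials. After precomposing $\gamma$ with its inverse we may thus assume
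that $v(x,0)=1$. The maps
$$
	\gamma_s(x,t)=\bigl(x+st\,u(x,st),\ t\,v(x,st)\bigr),\qquad s\in[0,1],
$$
join $\gamma_0=\id$ to $\gamma_1=\gamma$. They fix $Q\times\{0\}$ pointwise and
have Jacobian one there.

By compactness, all $\gamma_s$ are injective on some neighborhood $N$ of
$Q\times\{0\}$, and all images $\gamma_s(N)$ contain a fixed open convex
neighborhood $W$ of $Q\times\{0\}$. Choose an open convex neighborhood
$\Omega\subset N$ of $Q\times\{0\}$ such that $\gamma_s(\Omega)\subset W$ for all
$s$. Then $\gamma_s(\Omega)$ is the preimage of the convex set $\Omega$ under the
holomorphic map $\gamma_s^{-1}\colon W\to\C^n$. It is therefore Runge in $W$, and
hence in $\C^n$. The Anders\'en--Lempert theorem now applies.
\end{proof}

\begin{proof}[Proof of theorem \ref{Tmain2}]
We first establish the following claim.

{\em Let $n\in\{2,3\}$, let $Q\subset\C^{n-1}$ be compact and convex, and let
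$f\colon\C^n\to\C^n$ be a polynomial map which is an immersion near
$Q\times\{c\}$. Then $f$ is approximable on a neighborhood of $Q\times\{c\}$.}

We may assume that $c=0$. If $n=2$, let $\sigma=\id$. If $n=3$, lemma
\ref{Lshear} below gives an automorphism $\sigma$ of $\C^3$ such that the first
component of $\sigma\circ f(\cdot,0)$ has no critical points on $Q$. In both
cases $h=\sigma\circ f(\cdot,0)$ satisfies the hypotheses of lemma \ref{Lruled}
on a convex neighborhood $V$ of $Q$. Let $F$ be given by that lemma.

The maps $F$ and $\sigma\circ f$ are locally biholomorphic along $V\times\{0\}$
and agree there. At each point of this set there is thus a unique germ $\gamma$
which fixes the point and satisfies $F\circ\gamma=\sigma\circ f$. Each of these
germs fixes the nearby points of $V\times\{0\}$. By uniqueness they combine into
one map $\gamma$ near $Q\times\{0\}$, to which lemma \ref{Lgerm} applies. Hence
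$f=\sigma^{-1}\circ F\circ\gamma$ is a composition of approximable maps near
$Q\times\{0\}$. This proves the claim.

Now let $f$ be an immersion near a compact convex set $K\subset\C^n$. After
enlarging $K$ slightly we may assume that it is a polytope with nonempty
interior. Let $L$ be any closed cube containing $K$. There are polytopes
$$
	K=K_0\subset K_1\subset\cdots\subset K_m=L
$$
such that each $K_{j-1}$ is the intersection of $K_j$ with a closed half-space.

Suppose that we have an immersion near $K_{j-1}$. Approximate it on a convex
neighborhood of $K_{j-1}$ by a polynomial map, so closely that this map is still
an immersion near $K_{j-1}$. Choose complex affine coordinates in which the
half-space is $\{\Re t\le 0\}$. The claim shows that the hypothesis of lemma
\ref{Mainlemma} holds, and we obtain an approximating immersion near $K_j$.
After $m$ steps we have an immersion near $L$ which is as close as desired to $f$
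on $K$.

Repeat this along an exhaustion of $\C^n$ by cubes, with summable errors. The
limit is an entire map close to $f$ on $K$. Its Jacobian is a locally uniform
limit of functions without zeros, and it does not vanish identically if the
errors are small. By Hurwitz's theorem it has no zeros.
\end{proof}

\begin{proof}[Proof of theorem \ref{T3.1}]
Theorem \ref{Tmain2} shows that $\C^n$ has Property $S_n$ of \cite{F2}. We can
therefore apply \cite[Theorem 2.1]{F2}, which in our setting reads as follows.
\begin{itemize}
\item[(C)] Assume that the conclusion of theorem \ref{Tmain2} holds in dimension
$n$. Let $X$ be a Stein manifold of dimension $n$, let $S\subset X$ be a compact
$\cO(X)$-convex set, and let $\theta$ be a coframe which equals $df$ near $S$,
with $f$ holomorphic there. Then there is a homotopy of coframes $\theta_s$ from
$\theta_0=\theta$ to $\theta_1=dg$, where $g\colon X\to\C^n$ is an immersion. On
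$S$ one can arrange that $\theta_s=df_s$, where $f_1=g$ and the holomorphic maps
$f_s$ are uniformly as close to $f$ as desired.
\end{itemize}
This proves the theorem when $A=\emptyset$, and in particular it proves theorem
\ref{Tmain1}. To add interpolation we work, as in \cite{FS2}, on a thickening of
the union of $K$ with a compact piece of $A$.

Let $K'\supset K$ be any compact $\cO(X)$-convex set. We shall construct a pair
$(f',\theta')$ which satisfies the hypotheses of the theorem on $K'\cup A$. The
map $f'$ will agree with $f$ to order $r$ along $A$ and be arbitrarily close to
$f$ near $K$. The coframe $\theta'$ will be joined to $\theta$ by a homotopy
which is arbitrarily small on $K$. The theorem then follows by induction over an
exhaustion of $X$: with sufficiently small errors the maps converge to an
immersion, and the concatenated homotopies converge uniformly on compacts.

Choose a Stein domain $\Omega\Subset X$ containing $K'$ whose closure $L$ is
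$\cO(X)$-convex, and set $S=K\cup(A\cap L)$. This set is $\cO(X)$-convex. Indeed,
given $p\in L\bs S$, choose $u,v\in\cO(X)$ such that $u(p)=v(p)=1$, $u|_A=0$, and
$|v|<1$ on $K$. Then $uv^m$ separates $p$ from $S$ for large $m$. Hence $S$ has a
compact $\cO(X)$-convex neighborhood near which $\theta=df$. Apply (C) to this
neighborhood to obtain $g$ and $\theta_s$. By (A), which also holds on manifolds,
we have $f=g\circ\gamma_0$ on a fixed neighborhood of $S$, where $\gamma_0$ is as
close to the identity as we wish.

Embed $X$ in some $\C^M$, and let $\rho$ be a holomorphic retraction of a
neighborhood onto $X$. Let $\cI$ be the ideal sheaf of $A$. The map
$\gamma_0-\id$ defines a section of $(\cO/\cI^{r+1})^M$ over $\Omega$, which
tends to zero as $g\to f$. By Cartan's theorem B and the open mapping theorem,
it is the class of a map $w\in\cO(\Omega)^M$ which also tends to zero. The maps
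$\Gamma_s=\rho\circ(\id+sw)$, $s\in[0,1]$, are then biholomorphic and close to
the identity on a fixed neighborhood of $K'$. There $\Gamma_1$ agrees with
$\gamma_0$ to order $r$ along $A$.

It follows that $g\circ\Gamma_1$ is an immersion near $K'$ which agrees with $f$
to order $r$ along $A$ and is close to $f$ near $K$. By the Oka--Weil theorem with
interpolation, there is $f'\in\cO(X)^n$ which approximates $g\circ\Gamma_1$ near
$K'$ and agrees with $f$ to order $r$ along all of $A$. Since $r\ge1$, it is an
immersion near $K'\cup A$.

It remains to find $\theta'$. First follow the homotopy $\theta_s$, and then the
homotopy $d(g\circ\Gamma_s)$. Cut both off in the parameter $s$, so that they are
carried out in full near $K'$ and are stationary outside $\Omega$. Both are small
on $S$. The resulting coframe is close to $df'$ on $K'\cup(A\cap L)$ and equals
$df'$ on $A\bs L$. A linear interpolation, cut off near $K'\cup A$, turns it into
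the required coframe $\theta'$.
\end{proof}

\section{The case $\dim_\C X=3$}
For $n=2$ lemma \ref{Lruled} applies to every immersed disc, and the proofs are
complete. For $n=3$ it requires the surface to be nowhere tangent to the planes
$\{z_1=\mathrm{const}\}$. Nondegenerate tangencies survive small perturbations, so
we remove them by a large shear. We use the following theorem of Forstneri\v c
\cite[Theorem 2.1]{F1}.
\begin{itemize}
\item[(D)] Let $Y_0$ be a closed complex subvariety of a Stein manifold $Y$. Let
$u$ be a holomorphic function near $Y_0$ whose critical points form a discrete
subset of $Y_0$. For every $r\ge 1$ there is a function in $\cO(Y)$ which agrees
with $u$ to order $r$ along $Y_0$ and has the same critical points as $u$.
\end{itemize}

\begin{lemma}
\label{Lshear}
Let $h\colon\C^2\to\C^3$ be a polynomial map which is an immersion on an open
neighborhood $U$ of a compact set $Q\ne\emptyset$. There is a holomorphic
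automorphism $\sigma$ of $\C^3$ such that the first component of $\sigma\circ h$
has no critical points on $Q$.
\end{lemma}

\begin{proof}
The image of $h$ lies in an algebraic surface. After a linear change of
coordinates, the projection $(z_1,z_2,z_3)\mapsto(z_2,z_3)$ is finite on this
surface. Set $k=(h_2,h_3)$. On $U$ the map $k$ has discrete fibers, and $dk$ has
rank at least one.

It suffices to find $\psi\in\cO(\C^2)$ such that $\psi\circ k$ has no critical
points on $Q$. Indeed, by compactness the same is then true of
$h_1+M\,\psi\circ k$ for large $M$, and we can take
$$
	\sigma(z)=\bigl(z_1+M\psi(z_2,z_3),\,z_2,\,z_3\bigr).
$$

The set $Z=\{\det dk=0\}$ is empty or an algebraic curve. Choose an algebraic
curve $\Delta\subset\C^2$ containing $k(Z)$. Let $Z'$ be the set of points of
$Z\cap Q$ at which $Z$ is singular or $k|_Z$ is not an immersion. It is finite,
because $k|_U$ has discrete fibers. Let $P\subset\Delta$ be the finite set
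consisting of $k(Z')$ and the singular points of $\Delta$. For each $p\in P$ the
set $k^{-1}(p)\cap Q$ is finite. We can therefore choose a linear form $l_p$ on
$\C^2$ which is nonconstant on each branch of $\Delta$ at $p$ and satisfies
\begin{equation}
\label{eq:lp}
	l_p\circ dk_x\ne 0\qquad\text{for all } x\in k^{-1}(p)\cap Q.
\end{equation}
We shall construct $\psi\in\cO(\C^2)$ with the following properties:
\begin{itemize}
\item[(a)] $d\psi_p=l_p$ for every $p\in P$,
\item[(b)] the restriction of $\psi$ to $\Delta\bs P$ has no critical points, and
\item[(c)] $\psi$ has no critical points in $\C^2$.
\end{itemize}

Such a function solves our problem. Let $x\in Q$. If $x\notin Z$, then $dk_x$ is
invertible and (c) gives $d(\psi\circ k)_x\ne0$. If $k(x)\in P$, the same follows
from (a) and \eqref{eq:lp}. In the remaining case $x\in Z\bs Z'$, and $k(x)$ is a
smooth point of $\Delta$ outside $P$. Then $dk_x$ maps $T_xZ$ onto
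$T_{k(x)}\Delta$, and (b) applies.

Let $\varpi\colon\wt\Delta\to\Delta$ be the normalization. Each component of
$\wt\Delta$ is an open Riemann surface. By (D) there is $u\in\cO(\wt\Delta)$ with
no critical points outside $\varpi^{-1}(P)$ which agrees with $l_p\circ\varpi$ to
a prescribed order at all points over $p$, for every $p\in P$.

Let $\mathfrak m_p$ be the maximal ideal of $\cO_{\C^2,p}$. Germs on $\wt\Delta$
which vanish to sufficiently high order at the points over $p$ are pullbacks of
elements of $\mathfrak m_p^2$. This is because the product of $\mathfrak m_p^2$
with the conductor of $\Delta$ at $p$ is an ideal of finite codimension in the
normalized ring. If the prescribed order is high enough, $u$ therefore descends
to a holomorphic function on $\Delta$. Near each $p\in P$ this function is the
restriction of a germ congruent to $l_p$ modulo $\mathfrak m_p^2$.

We thus obtain a section of $\cO_{\C^2}/\mathcal J$, where $\mathcal J$ is the
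coherent sheaf of germs which vanish on $\Delta$ and belong to $\mathfrak m_p^2$
at each $p\in P$. Cartan's theorem B lifts it to a function
$\psi_0\in\cO(\C^2)$ satisfying (a) and (b). These two properties imply that
$\psi_0$ has no critical points on $\Delta$, and hence none in a neighborhood of
$\Delta$. Apply (D) again, with $Y=\C^2$ and $Y_0=\Delta$. We obtain a function
$\psi$ which satisfies (c) and has the same $1$-jet as $\psi_0$ along $\Delta$, so
it also satisfies (a) and (b).
\end{proof}

\begin{remark}
We do not settle Gromov's question for $n\ge 4$. Lemma \ref{Mainlemma} and
statement (C) hold in every dimension. The proofs in \S 3 therefore show that
theorems \ref{Tmain1}, \ref{Tmain2} and \ref{T3.1} (apart from the criterion
$c_1=0$) hold in a given dimension $n$ as soon as the claim in the proof of
theorem \ref{Tmain2} does. That claim concerns only an arbitrarily thin
neighborhood of a convex piece of a hyperplane.

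Our proof of the claim relies on the determinant in \eqref{eq:affine} being
affine in $s$. We obtain this from a fixed $2$-plane transverse to the
hypersurface. In dimension $n$ this requires $n-2$ coordinate functions which
restrict to a submersion on the hypersurface, whereas the shear in lemma
\ref{Lshear} produces only one.
\end{remark}

\bibliographystyle{amsplain}
\begin{thebibliography}{99}

\bibitem{AF} A.\ Alarc\'on and F.\ Forstneri\v c,
\emph{Oka-1 manifolds}, arXiv:2303.15855.

\bibitem{AL} E.\ Anders\'en and L.\ Lempert,
\emph{On the group of holomorphic automorphisms of $\C^n$},
Invent.\ Math.\ \textbf{110} (1992), 371--388.

\bibitem{BL} G.\ T.\ Buzzard and S.\ S.\ Y.\ Lu,
\emph{Algebraic surfaces holomorphically dominable by $\C^2$},
Invent.\ Math.\ \textbf{139} (2000), 617--659.

\bibitem{EG} Y.\ Eliashberg and M.\ Gromov,
\emph{Nonsingular mappings of Stein manifolds},
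Funct.\ Anal.\ Appl.\ \textbf{5} (1971), 156--157.

\bibitem{F1} F.\ Forstneri\v c,
\emph{Noncritical holomorphic functions on Stein manifolds},
Acta Math.\ \textbf{191} (2003), 143--189.

\bibitem{F2} F.\ Forstneri\v c,
\emph{Holomorphic submersions from Stein manifolds},
Ann.\ Inst.\ Fourier \textbf{54} (2004), 1913--1942.

\bibitem{F3} F.\ Forstneri\v c,
\emph{H-principle for complex contact structures on Stein manifolds},
J.\ Symplectic Geom.\ \textbf{18} (2020), 733--767.

\bibitem{FR} F.\ Forstneri\v c and J.-P.\ Rosay,
\emph{Approximation of biholomorphic mappings by automorphisms of $\C^n$},
Invent.\ Math.\ \textbf{112} (1993), 323--349; erratum, \textbf{118} (1994), 573--574.

\bibitem{FS1} F.\ Forstneri\v c and M.\ Slapar,
\emph{Stein structures and holomorphic mappings},
Math.\ Z.\ \textbf{256} (2007), 615--646.

\bibitem{FS2} F.\ Forstneri\v c and M.\ Slapar,
\emph{Deformations of Stein structures and extensions of holomorphic mappings},
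Math.\ Res.\ Lett.\ \textbf{14} (2007), 343--357.

\bibitem{G} M.\ Gromov,
\emph{Partial differential relations}, Springer, Berlin, 1986.

\bibitem{GN} R.\ C.\ Gunning and R.\ Narasimhan,
\emph{Immersion of open Riemann surfaces},
Math.\ Ann.\ \textbf{174} (1967), 103--108.

\bibitem{K} Y.\ Kusakabe,
\emph{Elliptic characterization and localization of Oka manifolds},
Indiana Univ.\ Math.\ J.\ \textbf{70} (2021), 1039--1054.

\end{thebibliography}
\end{document}
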